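\documentclass[12pt, oneside]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\usepackage[textwidth=6in, textheight=9in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\col}{{\sf Col}}

\begin{document}
\title[An additive lower bound for unknotting number]
{An additive lower bound for unknotting number,\\ sharp in every concordance class}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that every knot is smoothly concordant and S-equivalent to a knot
with the same unknotting number, chosen so that unknotting number is additive
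on all connected sums of the chosen knots and their mirror images, and is not
lowered by any further summand. The proof uses a new computable lower bound
for unknotting number, which is additive under connected sum and is not
determined by the concordance class and the Seifert form.
\end{abstract}

\maketitle


\section{Introduction}\label{sec:intro}


The unknotting number $u(K)$ counts the crossing changes needed to untie a
knot $K$, when arbitrary isotopies are allowed between them. An upper bound
for $u(K)$ can always be confirmed by exhibiting a diagram. The difficulty is
to know when to stop looking for a better one. Bernhard~\cite{bernhard} and
Jablan~\cite{jablan} conjectured that a first optimal crossing change can be
found in a diagram of minimal crossing number, which would have made the
search finite. Brittenham and Hermiller~\cite{bh17} disproved this, and
Lee~\cite{lee} has identified an explicit counterexample among their
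candidates. So we depend on lower bounds which take account of all diagrams
at once.

The standard lower bounds which can be arbitrarily large come from three
sources. There are concordance invariants, such as the slice genus. There are
invariants of the Seifert form, beginning with the bounds of
Wendt~\cite{wendt} and Nakanishi~\cite{nakanishi}; see~\cite{bf}. And there
are torsion orders in knot Floer homology~\cite{ae} and Khovanov
homology~\cite{alishahi}.

Connected sums show how little these bounds can see. Unknotting number is not
additive: Brittenham and Hermiller~\cite{bh25} found that
$u(7_1\#\overline{7_1})\leq 5$, although $u(7_1)=3$, and even the trefoil
takes part in such a failure~\cite{dkt}. The following much weaker statement
remains open (see~\cite{lackenby}); the case $n=2$ is a theorem of
Scharlemann~\cite{scharlemann}.

\begin{conjecture}\label{conj:sum}
A connected sum of $n$ nontrivial knots has unknotting number at least $n$.
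\end{conjecture}

For the sum of $n$ copies of a slice knot with Alexander polynomial $1$,
bounds of the first two kinds vanish. Those of the third kind do not grow
with $n$, since the torsion order of a sum is the largest torsion order of a
summand (see~\cite{jmz}). In this paper we construct a bound which does grow,
and show that every knot has a close relative for which this bound is exact.

\begin{theorem}\label{thm:main}
To every knot $J$ one can assign a knot $J^*$, smoothly concordant and
S-equivalent to $J$, with $u(J^*)=u(J)$, in such a way that
\[
u(J_1^*\#\cdots\#J_n^*)\;=\;u(J_1)+\cdots+u(J_n)\;\leq\;
u(J_1^*\#\cdots\#J_n^*\#L)
\]
for all knots $J_1,\ldots,J_n$ and $L$. The same holds if any of the
summands $J_i^*$ are mirrored or reversed.
\end{theorem}

To describe the bound, let $\F$ be an algebraic closure of the field $\F_2$,
and let $\Fr$ be the automorphism of $\SL_3(\F)$ which squares every entry of
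a matrix. Take an oriented diagram of $K$ with a chosen base arc. A
{\it Frobenius coloring} assigns a matrix $A_i\in\SL_3(\F)$ to each arc, and
the identity matrix to the base arc, so that
\begin{equation}\label{eqn:color}
A_l\,\Fr(A_i)=A_j\,\Fr(A_l)
\end{equation}
at each crossing whose Wirtinger relation is $x_lx_i=x_jx_l$. The colorings
form an affine algebraic set $\col_K$. It contains the {\it trivial
coloring}, in which every $A_i$ is the identity. We define
\[
\delta(K)=\tfrac18\max\{\dim C \mid C \textrm{ is a component of }\col_K
\textrm{ containing the trivial coloring}\},
\]
where components are irreducible components, and $8$ is the dimension of
$\SL_3$. We write $K^r$ for $K$ with its orientation reversed. Our more
precise result is the following.

\begin{theorem}\label{thm:delta}
The number $\delta(K)$ is an invariant of oriented knots, there is an
algorithm which computes it from any diagram, and the following hold.
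\begin{enumerate}[(a)]
\item If $K$ and $K'$ differ by a crossing change, then
$|\delta(K)-\delta(K')|\leq 1$. In particular, $0\leq\delta(K)\leq u(K)$.
\item $\delta(K\#L)=\delta(K)+\delta(L)$.
\item For every knot $J$ and every integer $k\geq u(J)$ there is a knot $K$,
smoothly concordant and S-equivalent to $J$, with
$\delta(K)=\delta(K^r)=u(K)=k$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:main} follows at once. Let $J^*$ be the knot given by
part~(c) for $k=u(J)$. We will see that $\delta(\overline K)=\delta(K^r)$, so
$\delta=u$ for $J^*$ and for its mirror images and reverses. Parts~(a)
and~(b) then give the lower bounds, and untying the summands one at a time
gives the upper bound.

We do not prove Conjecture~\ref{conj:sum} for all knots, and we do not obtain
an algorithm for $u(K)$. In fact $\delta$ vanishes on fibered knots
(Proposition~\ref{prop:fibered}).

Several of our ingredients have earlier sources. That identifying the two
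meridians at a crossing gives a common quotient of the two knot groups
underlies the bound of Ma and Qiu~\cite{maqiu}. The relation which makes
these meridians commute is studied in~\cite{jkrs}. Letting a stable letter
act as a Frobenius map is an idea of Borisov and Sapir~\cite{bs}, who used it
to prove residual finiteness of mapping tori. The matrix calculation in
Lemma~\ref{lem:normal} adapts the standard extraction of transvections
(see~\cite{sv}) to a ring without unit. The knots in part~(c) are in the
spirit of Kawauchi's imitations~\cite{kawauchi}.

Theorem~\ref{thm:delta} is proved in Section~\ref{sec:proof}.
Section~\ref{sec:further} contains some special cases, and
Section~\ref{sec:fut} lists questions which we leave open.


\section{The proof of Theorem~\ref{thm:delta}}\label{sec:proof}


We write $G(K)$ for the knot group and $[a,b]=aba^{-1}b^{-1}$. For an
oriented knot or tangle, $\lk$ is the homomorphism from the fundamental group
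of the exterior to $\Z$ which sends each oriented meridian to $1$. Homology
with coefficients in $\Lambda=\Z[\Z]$ is that of the associated infinite
cyclic cover.


\subsection{The invariant $\delta$}\label{sub:inv}


Form the group $\SL_3(\F)\rtimes\langle\tau\rangle$, where $\tau$ has
infinite order and $\tau A\tau^{-1}=\Fr(A)$. Equation~(\ref{eqn:color}) says
exactly that the assignment $x_i\mapsto A_i\tau$ respects the Wirtinger
relations. So $\col_K$ is the set of homomorphisms
\[
\rho\colon G(K)\to \SL_3(\F)\rtimes\langle\tau\rangle
\]
which send the meridian $\mu$ of the base arc to $\tau$. We write
$\rho(w)=\rho_0(w)\tau^{\lk(w)}$.

Call a function on an affine algebraic set {\it quasi-regular} if its
$2^n$-th power is regular for some $n$. These functions form an $\F$-algebra
closed under square roots, and their zero sets are Zariski closed. For each
$w\in G(K)$, the matrix $\rho_0(w)$ is a product of matrices
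$\Fr^{n}(A_i)^{\pm1}$ with $n\in\Z$, and so its entries are quasi-regular
functions of $\rho$.

\begin{lemma}\label{lem:inv}
The number $\delta(K)$ is computable, and depends only on the isomorphism
class of the pair $(G(K),\mu)$. It satisfies parts (a) and (b) of
Theorem~\ref{thm:delta}.
\end{lemma}

\begin{proof}
Any finite set of meridians which generates $G(K)$ embeds $\col_K$ as a
closed subset of a power of $\SL_3(\F)$. The coordinates given by one such
set are quasi-regular in those given by another, so all of them induce the
same topology. Irreducible components and their dimensions depend only on the
topology, which proves invariance. The equations~(\ref{eqn:color}) and the
trivial coloring are defined over $\F_2$. Hence $\delta(K)$ can be found by
computing the minimal primes of an ideal in a polynomial ring over $\F_2$,
together with their dimensions~\cite{seidenberg}.

For part~(a), take diagrams of $K$ and $K'$ which differ at one crossing. Let
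$Y\subset\col_K$ be the set where $A_l^{-1}A_i=1$ at that crossing. A matrix
of determinant $1$ is the identity as soon as all of its entries other than
the last diagonal one are those of the identity, so $Y$ is cut out by $8$
equations. Let $C$ be a component of $\col_K$ of dimension $8\delta(K)$
containing the trivial coloring. The set $C\cap Y$ also contains the trivial
coloring, and by Krull's height theorem each of its components has dimension
at least $8\delta(K)-8$.

Now $Y$ consists of the colorings in which all of the strands at the crossing
have the same color. This condition does not depend on which strand is on
top, so $Y$ is also a closed subset of $\col_{K'}$. Therefore
$\delta(K')\geq\delta(K)-1$, and the opposite inequality holds by symmetry.
The unknot has just one coloring, and so $\delta(K)\leq u(K)$.

For part~(b), the group $G(K\#L)$ is the amalgam of $G(K)$ and $G(L)$ along
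their meridians, so $\col_{K\#L}=\col_K\times\col_L$. The components of a
product are the products of components.
\end{proof}

All oriented meridians are conjugate, so $\delta$ is an invariant of oriented
knots. Both $\overline K$ and $K^r$ give the pair $(G(K),\mu^{-1})$, and hence
$\delta(\overline K)=\delta(K^r)$.


\subsection{A group of matrices}\label{sub:group}


In this subsection we build a finitely generated group with an
$8$-dimensional family of representations as above. Its commutator subgroup
is perfect, and is killed by a single relation of the kind that a crossing
change can supply.

Let $e_{ij}(a)$ denote the $3\times3$ elementary matrix with $(i,j)$ entry
$a$. We will use the identities $e_{ij}(a+b)=e_{ij}(a)e_{ij}(b)$ and
\begin{equation}\label{eqn:steinberg}
[e_{il}(a),e_{lj}(b)]=e_{ij}(ab)\qquad (i,j,l \textrm{ distinct}).
\end{equation}
Define a matrix over $\F_2[y_1,\ldots,y_8]$ by
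\[
g=e_{21}(y_1)e_{31}(y_2)e_{32}(y_3)\cdot
e_{12}(y_4)e_{21}(y_4)e_{23}(y_5)e_{32}(y_5)\cdot
e_{12}(y_6)e_{13}(y_7)e_{23}(y_8).
\]
Its first two leading principal minors are $1+y_4^2$ and $1+y_5^2$. So at a
point of $\F^8$ where $g=1$ we have $y_4=y_5=0$. The two triangular factors
must then be trivial as well. That is, $g=1$ only at the origin $o$.

Set $v=g\,\Fr(g)^{-1}$ and $c=\Fr(v)v^{-1}$. When $\tau$ acts by $\Fr$ we
have $g\tau g^{-1}=v\tau$ and
\[
c=[\tau,\,g\tau g^{-1}].
\]

\begin{lemma}\label{lem:f}
There is a polynomial $f\in\F_2[y_1,\ldots,y_8]$ with $f(o)=1$ such that $o$
is the only point of $W=\{p\in\F^8\mid f(p)\neq0\}$ at which $c$ is a scalar
matrix.
\end{lemma}

\begin{proof}
At a point where $c$ is scalar, $\Fr(v)=\omega v$ with $\omega^3=1$. Then
$\Fr^2(v)=\omega^3v=v$, so $v\in\SL_3(\F_4)$. The value of $v$ determines
that of $g$ up to right multiplication by $\SL_3(\F_2)$. Hence the set where
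$c$ is scalar is the preimage under $g$ of a finite set. Since $o$ is the
whole preimage of the identity, removing $o$ leaves a closed set. This closed
set is Galois invariant, so it is defined by polynomials over $\F_2$, and one
of them is nonzero at $o$.
\end{proof}

Let $R$ be the ring obtained from $R_0=\F_2[y_1,\ldots,y_8,1/f]$ by adjoining
the $2^n$-th roots of all of its elements, for all $n$. Elements of $R$ are
quasi-regular functions on $W$. Let $\m\subset R$ be the ideal of those which
vanish at $o$. By taking square roots, every element of $\m$ is a product of
any given number of elements of $\m$. Define
\[
E=\langle e_{ij}(a)\mid a\in\m,\ i\neq j\rangle\leq\SL_3(R),
\qquad B=E\rtimes\langle\tau\rangle,
\]
where $\tau$ acts by $\Fr$. Then $g,c\in E$, and $E$ is perfect by
Equation~(\ref{eqn:steinberg}).

The algebra $R_0$ is generated by the nine elements $y_1,\ldots,y_8$ and
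$y_9=1+1/f$, which lie in $\m$. So every element of $\m$ is a sum of nonempty
products of the elements $y_s^{2^n}$ with $n\in\Z$. It follows that $E$ is
generated by the conjugates, by powers of $\tau$, of the finitely many
matrices $e_{ij}(y_s)$.

Evaluation at a point $p\in W$ gives a homomorphism
\[
\mathrm{ev}_p\colon B\to\SL_3(\F)\rtimes\langle\tau\rangle,
\qquad \tau\mapsto\tau,
\]
and $p$ can be recovered from the images of $e_{12}(y_1),\ldots,e_{12}(y_8)$.

\begin{lemma}\label{lem:normal}
The normal closure of $c$ in $B$ is $E$.
\end{lemma}

\begin{proof}
Let $E_0\leq E$ be this normal closure, and let
\[
I=\{r\in R\mid e_{ij}(ra)\in E_0 \textrm{ for all } a\in\m
\textrm{ and all } i\neq j\}.
\]
This is an ideal of $R$. It is radical, because conjugation by $\tau^{-1}$
takes $e_{ij}(r^2a^2)$ to $e_{ij}(ra)$. To show that $r\in I$ it is enough to
check the defining condition for one pair $(i,j)$. Indeed,
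Equation~(\ref{eqn:steinberg}) passes the condition from $(i,j)$ to $(i,l)$
and to $(l,j)$, and so to all six pairs.

We claim that the off-diagonal entries of any $n\in E_0$ lie in $I$. After
relabeling the indices, it suffices to treat $n_{21}$. Write $n'=n^{-1}$, take
$a,b,d\in\m$, and set
\[
s=e_{12}(an'_{31})\,e_{13}(an'_{21}),\qquad h=s^{-1}nsn^{-1}\in E_0 .
\]
In characteristic $2$, the cofactor formula for the inverse of $n'$ gives
$(0,n'_{31},n'_{21})\,n'=(0,n_{31},n_{21})$. Therefore
\[
nsn^{-1}=1+a\,(n_{11},n_{21},n_{31})^{T}(0,n_{31},n_{21}).
\]
It follows that $h$ has first column $(1,0,0)^T$ and second row
$(0,\,1+an_{21}n_{31},\,an_{21}^2)$. Hence $E_0$ contains
\[
h^{-1}e_{12}(b)\,h\,e_{12}(b)^{-1}
=e_{12}(ab\,n_{21}n_{31})\,e_{13}(ab\,n_{21}^2).
\]
The commutator of this element with $e_{32}(d)$ is $e_{12}(abd\,n_{21}^2)$.
So $n_{21}^2\in I$, and the claim follows since $I$ is radical.

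Suppose that all elements of $I$ vanish at a point $p\in W$ other than $o$.
By the claim, every element of $E_0$ is diagonal at $p$. Choose $a\in\m$ with
$a(p)\neq0$. At $p$, the $(i,j)$ entry of $e_{ij}(a)\,c\,e_{ij}(a)^{-1}$ is
$a(c_{jj}-c_{ii})$, and so $c$ is scalar there. This contradicts
Lemma~\ref{lem:f}. The Nullstellensatz now shows that the radical ideal
$I\cap R_0$ contains $\m\cap R_0$, and so $\m\subseteq I$. Thus
$e_{ij}(a)=e_{ij}(a^{1/2}a^{1/2})\in E_0$ for every $a\in\m$.
\end{proof}

To deal with both orientations of a knot at once, we use two copies of $B$.
In $B\times B$, set $N=E\times E$, $t=(\tau,\tau^{-1})$ and $\gamma=(g,g)$,
and let $\Gamma=N\rtimes\langle t\rangle$. Both projections
$\mathrm{pr}_1,\mathrm{pr}_2\colon\Gamma\to B$ are onto.

\begin{corollary}\label{cor:gamma}
The group $\Gamma$ is finitely generated. Its subgroup $N$ is perfect, and is
the normal closure of $[t,\gamma t\gamma^{-1}]$.
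\end{corollary}

\begin{proof}
The element $t$ and the matrices $e_{ij}(y_s)$ in the two factors generate
$\Gamma$, and $N$ is perfect since $E$ is. Let $N_0\leq N$ be the normal
closure in question. Two elements commute if and only if their inverses do,
so by Lemma~\ref{lem:normal} both projections take $N_0$ onto $E$. Then $N_0$
contains $[N_0,E\times1]=E\times 1$, and likewise $1\times E$.
\end{proof}


\subsection{Replacing a crossing}\label{sub:tangle}


Next we place the group $\Gamma$ inside a single crossing. Let $T_+$ be an
oriented tangle in a ball $D$ consisting of one crossing, of either sign, and
let $T_-$ be the result of changing it. We write $X(T)$ for the exterior of a
tangle $T$.

\begin{proposition}\label{prop:tangle}
There is an oriented $2$-string tangle $T^*$ in $D$, with the same endpoints
as $T_+$, such that:
\begin{enumerate}
\item One crossing change turns $T^*$ into $T_-$.
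\item $T^*$ is smoothly concordant to $T_+$, relative to the endpoints.
\item There is a map $X(T^*)\to X(T_+)$ which is the identity on $\partial D$,
restricts to a homeomorphism between the boundaries, and induces an
isomorphism on homology with $\Lambda$ coefficients.
\item There is an epimorphism $\pi_1X(T^*)\to\Gamma$ which sends each loop
$w$ on $\partial D$ to $t^{\lk(w)}$.
\end{enumerate}
\end{proposition}

We first fix a model. Take $D=D^2\times[-2,2]$, with $T_-$ a pair of vertical
strands. Let $\alpha$ be a rising arc in the vertical strip between them,
which leaves one strand below height $-1$, is vertical between heights $-1$
and $1$, and ends on the other strand above height $1$. Let $D_0$ be a small
ball neighborhood of $\alpha$. The tangle $T_+$ is obtained from $T_-$ by
pushing a finger along $\alpha$, inside $D_0$, and making a clasp at its tip.
We take the finger to be vertical between heights $-1$ and $1$.

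Let $V$ be the common exterior of $T_+$ and $T_-$ outside of $D_0$. Then
$V\cong\Sigma\times[0,1]$, where $\Sigma$ is a four-holed sphere,
$\Sigma\times0\subset\partial D_0$ and $\Sigma\times1\subset\partial D$. The
two strands of $T_\pm\cap D_0$ are separated by a disk $\Delta_\pm$, whose
boundary is a curve $z_\pm$ on $\Sigma\times0$. Up to homeomorphism,
$X(T_\pm)$ is $V$ with a $2$-handle attached along $z_\pm$, and $z_-$ is a
meridian of $\alpha$. Imposing the Wirtinger relations of both crossings
makes the meridians of the two strands commute, so
\begin{equation}\label{eqn:abelian}
\pi_1\Sigma/\langle\!\langle z_+,z_-\rangle\!\rangle \textrm{ is abelian.}
\end{equation}

Between heights $-1$ and $1$, the manifold $V$ is $P\times[-1,1]$, where $P$
is a disk with three holes. Let $Q=P\times[-1,0]$, and let $\overline Q$ be
its reflection $P\times[0,1]$. The rest of $V$ consists of two collars, so
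the inclusion $Q\subset V$ is a homotopy equivalence, and any link in $V$ can
be isotoped into $Q$. Let $H$ be the part of $D_0$ between heights $-1$ and
$0$. It is a $2$-handle attached to $Q$ along $z_-$, and it misses $T_-$.

\begin{lemma}\label{lem:surgery}
There is a compact $3$-manifold $Q'$ with $\partial Q'=\partial Q$ such that:
\begin{enumerate}[(i)]
\item $Q'\cup H$ is homeomorphic to $Q\cup H$, relative to the boundary.
\item The identity map of the boundary extends to a map $\phi\colon Q'\to Q$.
\item If $X'$ is obtained from $X(T_+)$ by replacing $Q$ with $Q'$, then there
is an epimorphism $\pi_1X'\to\Gamma$ which sends each loop $w$ on
$\partial D$ to $t^{\lk(w)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The plan is to alter $Q$ so as to create the epimorphism, and then to undo
the alteration by a surgery which the epimorphism does not detect.

Let $\ell$ be the curve $z_+\times\frac12$ in $V$. In $X(T_+)$ it bounds the
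disk $\Delta=\Delta_+\cup(z_+\times[0,\frac12])$. So
\[
\pi_1(X(T_+)\setminus\ell)=\pi_1X(T_+)*\langle\mu_\ell\rangle,
\]
where the first factor is carried by loops missing $\Delta$, and $\mu_\ell$
is a meridian of $\ell$. Define a homomorphism $\theta$ to $\Gamma$ by
$\theta(w)=t^{\lk(w)}$ on the first factor and $\theta(\mu_\ell)=\gamma$. It
has the required values on $\partial D$, and it kills both $z_+$ and the
longitude of $\ell$ given by $\Delta$.

A path on $\Sigma\times0$ from one strand of $T_+$ to the other, crossing
$z_+$ once, meets $\Delta$ once. So the image under $\theta$ of
$\pi_1(\Sigma\times0)$ contains a pair of elements which is conjugate to the
pair $t,\ \gamma^{\pm1}t\gamma^{\mp1}$. By~(\ref{eqn:abelian}) and
Corollary~\ref{cor:gamma},
\begin{equation}\label{eqn:z}
\textrm{the normal closure of $\theta(z_-)$ in $\Gamma$ contains $N$.}
\end{equation}
We now move $\ell$ into the interior of $Q$ by an ambient isotopy of $V$ which
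fixes $\partial V$, carrying $\theta$ and the longitude along.

Since $N$ is perfect, we can write $\gamma=[a_1,b_1]\cdots[a_q,b_q]$ with
$a_j,b_j\in N$. By inserting commutators of the form $[a,1]$, we may assume
that $t$ and the elements $a_j,b_j$ generate $\Gamma$. Let $S$ be a compact
orientable surface of genus $q$ with one boundary component. Replace a
neighborhood $D^2\times S^1$ of $\ell$, framed by the longitude, with
$S\times S^1$. This changes $Q$ into a manifold $Q_1$, and $X(T_+)$ into a
manifold $X_1$. Extend $\theta$ over $\pi_1X_1$ by sending the $S^1$ factor
to $1$ and the standard generators of $\pi_1S$ to $a_j,b_j$. Since
$\pi_1Q_1\to\pi_1X_1$ is onto, we obtain an epimorphism
$\theta\colon\pi_1Q_1\to\Gamma$. Pinching $S$ onto a disk gives a second
homomorphism $\psi\colon\pi_1Q_1\to\pi_1Q$, which kills $\pi_1S$ and agrees
with the inclusion on $\pi_1\partial Q$.

Let $Z$ be the normal closure of $z_-$ in $\pi_1Q_1$. By~(\ref{eqn:z}),
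$\theta(Z)\supseteq N$. The normal subgroup $\theta(\ker\psi)$ contains every
$a_j$ and $b_j$, so it contains $N$ as well. Taking commutators, we find that
\begin{equation}\label{eqn:both}
\theta(Z\cap\ker\psi)\supseteq[N,N]=N .
\end{equation}

Let $M\subset S\times S^1$ be the link made of the standard curves on $S$,
with those mapping to the $a_j$ at one point of $S^1$ and those mapping to the
$b_j$ at another. Surgery on $M$, with the surface framings, turns
$S\times S^1$ back into $D^2\times S^1$, relative to the boundary. (On each
handle of $S$, this reverses two of the three surgeries on the Borromean
rings which produce the $3$-torus.) So this surgery turns $Q_1$ into $Q$.

Each component of $M$ lies in $\ker\psi$ and is sent into $N$ by $\theta$.
By~(\ref{eqn:both}), we can multiply it by an element of $Z$ so that it lies
in $\ker\psi\cap\ker\theta$. Sliding a component over the $2$-handle $H$
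multiplies it by a conjugate of $z_-^{\pm1}$. By general position, every such
conjugate arises from an embedded band whose interior misses the link. Hence
$M$ is isotopic in $Q_1\cup H$, as a framed link, to a link $M'\subset Q_1$
all of whose components lie in $\ker\psi\cap\ker\theta$.

Let $Q'$ be the result of surgery on $M'$. The isotopy proves~(i). Restricted
to the exterior of $M'$, the homomorphisms $\psi$ and $\theta$ have the same
images as before, and kill each torus around $M'$. So they extend over the
surgery. For $\theta$, this proves~(iii). For $\psi$, it gives a homomorphism
$\pi_1Q'\to\pi_1Q$ which agrees with the inclusion on the boundary. Since
$\partial Q$ is connected and $Q$ is aspherical, this proves~(ii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tangle}]
By~(i), $Q'$ is the exterior of a framed $3$-string link $\beta$ in
$D^2\times[-1,0]$, which becomes trivial when the strand corresponding to
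$\alpha$ is deleted. Replace $Q$ by $Q'$, and $\overline Q$ by the reflection
$\overline{Q'}$. The ambient manifold is still a ball, and $T_+$ becomes a
tangle $T^*$. It is obtained by tying the contents of the three vertical
tubes into the framed string link $\beta\overline\beta$.

If we undo the clasp and retract the finger inside $D_0$, the tube around
$\alpha$ is left empty. By~(i) and its reflection, the resulting tangle is
$T_-$. This proves~(1).

The product of a string link and its reflection is smoothly concordant to the
trivial string link~\cite{ledimet}. The concordance is obtained by spinning
$\beta$ through a half turn, and so it extends to the framed tubes. Carrying
along the strands inside the tubes proves~(2).

For~(3), extend $\phi$ by the identity on $H$. Using~(i), the extension is a
map from the handlebody $Q\cup H$ to itself which fixes the boundary. It
therefore induces the identity on $\pi_1$, and is a homotopy equivalence.
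Since $\lk(z_-)=0$, the coefficient system $\Lambda$ extends over $H$. By
excision and the five lemma, $\phi\colon Q'\to Q$ induces an isomorphism on
homology with $\Lambda$ coefficients. Now define $X(T^*)\to X(T_+)$ to be
$\phi$ on $Q'$, the reflected map $\overline\phi$ on $\overline{Q'}$, and the
identity elsewhere. The Mayer--Vietoris sequence gives~(3).

Using $\overline\phi$ alone gives a map $X(T^*)\to X'$. It has degree one, so
it is onto on fundamental groups. Composing with the epimorphism in~(iii)
proves~(4).
\end{proof}


\subsection{Proof of Theorem~\ref{thm:delta}(c)}\label{sub:end}


Choose a diagram of $J$ with $k$ marked crossings, such that changing all of
them gives the unknot. If $k>u(J)$, the extra marked crossings can be small
curls. Let $K$ be the result of replacing each marked crossing by the
corresponding tangle $T^*$. By parts~(1) and~(2) of
Proposition~\ref{prop:tangle}, $u(K)\leq k$ and $K$ is smoothly concordant to
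$J$.

The maps in part~(3) fit together to give a degree one map from the exterior
of $K$ to that of $J$. It is a meridian-preserving homeomorphism on the
boundary, and induces an isomorphism of Alexander modules. By naturality of
Poincar\'e duality, it is an isometry of Blanchfield forms. Knots with
isometric Blanchfield forms are S-equivalent, by a theorem of
Trotter~\cite{trotter}.

For a point $(p_1,\ldots,p_k)\in W^k$, define a coloring of $K$ as follows.
Outside of the $k$ tangles, send $w$ to $\tau^{\lk(w)}$. On the $i$-th tangle,
use the epimorphism of part~(4), followed by
$\mathrm{ev}_{p_i}\circ\mathrm{pr}_1$. These homomorphisms agree on the
four-holed spheres, so van Kampen's theorem gives a map $W^k\to\col_K$. It
sends $(o,\ldots,o)$ to the trivial coloring. It is injective, because the
group of the $i$-th tangle maps onto $B$, and $\mathrm{ev}_{p_i}$ determines
$p_i$.

The coordinates of this map are quasi-regular. Applying $\Fr$ to every color
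is a bijection of $\col_K$ which fixes the trivial coloring, and after doing
so enough times we have an injective morphism $W^k\to\col_K$. Since $W^k$ is
irreducible of dimension $8k$, so is the closure of the image. Hence
$\delta(K)\geq k$.

The projection $\mathrm{pr}_2$ sends $t^{-1}$ to $\tau$, so the same argument
with $\mathrm{pr}_2$ gives $\delta(K^r)\geq k$. By Lemma~\ref{lem:inv}, both
numbers are at most $u(K)\leq k$. This completes the proofs of
Theorems~\ref{thm:delta} and~\ref{thm:main}. \qed


\section{Further examples}\label{sec:further}


For a first example, take $J=7_1$. Then $J^*$ has the concordance class, the
Seifert form (up to S-equivalence) and the unknotting number of $7_1$, but
\[
u(J^*\#\overline{J^*})=6>u(7_1\#\overline{7_1}).
\]
In the same way, every failure of additivity disappears when the summands are
replaced by suitable knots which share these three invariants with them.

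Second, take $J$ to be the unknot and $k=1$. We obtain a smoothly slice knot
$K_0$ with Alexander polynomial $1$ and $\delta(K_0)=u(K_0)=1$. Write $nK_0$
for the sum of $n$ copies of $K_0$. Parts~(a) and~(b) of
Theorem~\ref{thm:delta} give the following.

\begin{corollary}\label{cor:ray}
We have $u(nK_0)=n$ for all $n\geq0$. For every knot $L$, the least number of
crossing changes taking $L\#mK_0$ to $L\#nK_0$ is $|m-n|$.
\end{corollary}

So every knot begins an infinite geodesic ray in the Gordian graph, along
which neither the smooth concordance class nor the S-equivalence class
changes.

Finally, there are many knots about which $\delta$ says nothing.

\begin{proposition}\label{prop:fibered}
If $K$ is fibered, then $\delta(K)=0$.
\end{proposition}

\begin{proof}
Otherwise $\col_K$ contains an irreducible curve through the trivial
coloring. Take a valuation of its function field centered at that point, and
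extend it to all $2^n$-th roots. For $w$ in the commutator subgroup $G(K)'$,
the entries of $\rho_0(w)-1$ have positive valuation. Since $G(K)'$ is
finitely generated, these valuations have a least value $\epsilon>0$,
attained on a generator. It is finite, because the curve contains nontrivial
colorings. But conjugation by $\mu$ is an automorphism of $G(K)'$ which
doubles all of these valuations. So $\epsilon=2\epsilon$, a contradiction.
\end{proof}


\section{The future}\label{sec:fut}


The definition of $\delta$, and the proof of Lemma~\ref{lem:inv}, work with
$\SL_3$ replaced by $\SL_d$, and squaring replaced by the Frobenius map of any
finite field. This gives infinitely many computable additive lower bounds. We
have not computed them for knots in the tables, and the knots constructed here
are surely very large. What is the smallest knot with Alexander polynomial $1$
on which one of these bounds is positive? Is one of them positive on the
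Kinoshita--Terasaka knot or the Conway knot?

Conjecture~\ref{conj:sum} holds for sums of nontrivial knots with $\delta=u$,
and by Theorem~\ref{thm:delta} there are such knots in every concordance class
and every S-equivalence class. For general summands it remains open. We do
not even know whether $u(nK)$ is unbounded for every nontrivial knot $K$.

If $\delta(K)=u(K)$, then a search through the diagrams of $K$ will reach the
lower bound, and so will end with a proof of the value of $u(K)$. Moreover,
every knot in a shortest unknotting sequence for $K$ again has $\delta=u$.
Must such a sequence be visible in minimal diagrams? That is, does the
Bernhard--Jablan Conjecture hold for this class of knots?


\end{document}
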